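\documentclass[reqno,10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\BA}{\mathbb A}\newcommand{\BF}{\mathbb F}\newcommand{\BG}{\mathbb G}
\newcommand{\BP}{\mathbb P}\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}\newcommand{\CE}{\mathcal E}\newcommand{\CI}{\mathcal I}
\newcommand{\CL}{\mathcal L}\newcommand{\CN}{\mathcal N}\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}\newcommand{\CU}{\mathcal U}
\newcommand{\bI}{\mathbf I}\newcommand{\bGa}{\boldsymbol\Gamma}\newcommand{\RG}{\mathrm G}
\newcommand{\br}{\breve}\newcommand{\wt}{\widetilde}
\newcommand{\Adm}{\mathrm{Adm}}\newcommand{\gr}{\operatorname{gr}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\der}{\mathrm{der}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
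\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\numberwithin{equation}{subsection}
\begin{document}
\title[Inertia groups and Shimura varieties with deep level]{Inertia groups and the reduction of Shimura varieties with arbitrarily deep level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the inertia group of the whole $p$-level tower of a Shimura variety at every point of the special fiber of its Iwahori integral model. It depends only on the Kottwitz--Rapoport stratum of the point, and it is an explicit subgroup of Bruhat--Tits type. For every open subgroup of the Iwahori, this describes the special fiber of the normalized integral model, stratum by stratum and up to universal homeomorphism. It also yields a description of the points, in the style of Langlands and Rapoport, by affine Deligne--Lusztig varieties of higher level. We assume that the group splits over an unramified extension of $\BQ_p$ and that $p>2$ ($p>3$ for the exceptional types).
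\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Much is known about the reduction modulo $p$ of a Shimura variety when the level at $p$ is parahoric. For a smaller level there is an obvious integral model, namely the normalization of a parahoric model in the Shimura variety. Outside a few families, it has not even been known how many points this model has above a given point of the parahoric model. In \cite{PR26}, Pappas and Rapoport use toric schemes to study the first layer below an Iwahori subgroup, which is tame and abelian. They set the normalization aside, for lack of a method to analyze it.

The aim of this paper is to compute the inertia groups of all layers at once, including the wild and non-abelian ones. We then deduce a description of the points of the normalization at any level contained in an Iwahori subgroup.

\subsection{}
Consider first the modular curve, with the standard Iwahori subgroup $I\subset\GL_2(\BZ_p)$. The special fiber at level $I$ consists of two ordinary strata and the supersingular points. The corresponding inertia groups in the tower are
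\[
\begin{pmatrix}\BZ_p^*&\BZ_p\\0&1\end{pmatrix},\qquad
\begin{pmatrix}1&0\\p\BZ_p&\BZ_p^*\end{pmatrix},\qquad I .
\]
This accounts for the picture of Katz and Mazur \cite[Ch.~13]{KM}: at level $\Gamma(p^n)$ one finds Igusa curves indexed by $\BP^1(\BZ/p^n)$, all passing through every supersingular point. Their analysis uses Drinfeld level structures, and hence the fact that the formal groups have dimension one.

\subsection{}\label{ss:main}
Let $(\RG,X)$ be a Shimura datum whose center has the same split rank over $\BQ$ and over $\BR$. Put $G=\RG_{\BQ_p}$ and $k=\bar\BF_p$. Throughout the paper we assume:
\begin{itemize}
\item[(H)] $G$ splits over $\br\BQ_p$, and $p>2$. If $G$ has a factor of type $E_6$ or $E_7$, then $p>3$.
\end{itemize}
The group $G$ need not be quasi-split. Let $\CI$ be an Iwahori group scheme of $G$, and put $I=\CI(\BZ_p)$ and $\br I=\CI(\br\BZ_p)$. Fix a sufficiently small level $K^p$ away from $p$, and a $p$-adic completion $E$ of the reflex field. Let $\CS_I$ be the canonical integral model over $O_E$ in the sense of \cite{PR24}. It exists for data of abelian type \cite{PR24,DvHKZ,DY}; see \cite{MY} for further cases. For an open subgroup $K\subset I$, let $\CS_K$ be the normalization of $\CS_I$ in the Shimura variety of level $KK^p$.

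Let $T\subset\CI$ be a torus over $\BZ_p$ which is maximal in $G$. Denote by $\Phi$ its roots over $\br\BQ_p$, by $W_0$ its Weyl group, and by $\sigma$ the Frobenius. A point $x\in\CS_I(k)$ defines an element $b_x\in G(\br\BQ_p)$, up to $\sigma$-conjugation by $\br I$. It lies in $\br Iw\br I$ for some $w$ in the admissible set $\Adm(\mu)$; we use this to fix the sign of the minuscule cocharacter $\mu$. The points with given $w$ form the Kottwitz--Rapoport stratum $\CS_{I,w}$. We attach to $w$ the following data:
\begin{align*}
A_w&=\{\mu'\in W_0\mu\mid w\le t_{\mu'}\},\\
\Psi_w&=\{\alpha\in\Phi\mid \la\alpha,\sigma^i\mu'\ra<0\text{ for some }\mu'\in A_w\text{ and some }i\},\\
\Lambda_w&=\text{the subgroup of $X_*(T)$ generated by all $\sigma^i\mu'$ with $\mu'\in A_w$.}
\end{align*}
Let $T_w\to T$ be the homomorphism of tori over $\BZ_p$ given by $\Lambda_w\subset X_*(T)$. Let $\br H_w$ be the closed subgroup of $\br I$ generated by the groups $U_\alpha(\br\BQ_p)\cap\br I$ for $\alpha\in\Psi_w$, and let $H_w=\br H_w^\sigma$. We define
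\[
\Gamma_w=H_w\cdot\operatorname{im}\big(T_w(\BZ_p)\to T(\BZ_p)\big)\subset I .
\]

\begin{theorem}\label{thm:main}
Let $x\in\CS_{I,w}(k)$. The stabilizers in $I$ of the points of $\varprojlim_K\CS_K(k)$ above $x$ are the conjugates of $\Gamma_w$. In particular, for every open subgroup $K\subset I$, the fiber of $\CS_K(k)\to\CS_I(k)$ over $x$ is in bijection with $\Gamma_w\backslash I/K$.
\end{theorem}

We deduce this from a local statement, Theorem \ref{thm:local}, which holds for all local Shimura data satisfying (H). In general, $\Gamma_w$ does not come from a parabolic subgroup. Even on strata in the basic locus, its pro-$p$ part can be a proper open subgroup of the pro-unipotent radical of $I$, cf.~\S\ref{s:ex}.

\begin{corollary}\label{cor:strata}
Let $K\subset I$ be an open subgroup.
\begin{itemize}
\item[i)] Over $\CS_{I,w}$, the morphism $\CS_K\to\CS_I$ becomes finite \'etale of degree $\#(\Gamma_w\backslash I/K)$ after perfection.
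\item[ii)] The morphism $\CS_K\to\CS_I$ is \'etale at the point $\Gamma_wgK$ above $x\in\CS_{I,w}(k)$ if and only if $g^{-1}\Gamma_wg\subset K$.
\end{itemize}
\end{corollary}

\subsection{}
We can also say how the fibers fit together. For $b\in G(\br\BQ_p)$, let $X_w(b)\subset G(\br\BQ_p)/\br I$ be the affine Deligne--Lusztig set, and let $X(\mu,b)$ be the union of these sets over $\Adm(\mu)$. For data of Hodge type, the isogeny classes in $\CS_I(k)$ have the form
\begin{equation}\label{eq:unif}
J(\BQ)\backslash X(\mu,b)\times\RG(\BA_f^p)/K^p ,
\end{equation}
where $J$ is a group of quasi-isogenies; see \cite[\S4.10]{PR24} and \cite{GLX} for the precise hypotheses.

Let $\br\Gamma_w^+$ be the group generated by $\br H_w$ and the groups $\lambda(1+p\br\BZ_p)$ for $\lambda\in\Lambda_w$. We will see that $w$ preserves $\Lambda_w$. Let $\Theta'_w\subset T(k)\subset T(\br\BZ_p)$ be the image of $T_w(k)^{w\sigma}$. For a suitable lift $\dot w$ of $w$, specified in \S\ref{ss:points}, put
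\[
X_w^\infty(b)=\{g\in G(\br\BQ_p)\mid g^{-1}b\sigma(g)\in\br\Gamma_w^+\dot w\br\Gamma_w^+\}\big/\,\br\Gamma_w^+\Theta'_w .
\]
Let $N_w$ be the normalizer of $\Gamma_w$ in $I$. We will show that $X^\infty_w(b)$ is an $N_w/\Gamma_w$-torsor over $X_w(b)$, for an explicit action by right translations.

\begin{theorem}\label{thm:LR}
Consider an isogeny class in $\CS_I(k)$ with a uniformization \eqref{eq:unif} which is compatible with the shtukas and with the Frobenius. For every open subgroup $K\subset I$, its inverse image in $\CS_K(k)$ is
\[
J(\BQ)\Big\backslash\Big(\coprod_{w\in\Adm(\mu)}X_w^\infty(b)\times^{N_w}I/K\Big)\times\RG(\BA_f^p)/K^p .
\]
The Frobenius acts through $g\mapsto(b\sigma)^{[E:\BQ_p]}(g)$.
\end{theorem}

\subsection{}
We now outline the proof. On the tube of $x$, a level structure is a solution $g$ of an equation $g=h\phi(g)$ in the Witt vectors of a perfectoid ring, where $h$ is a deformation of $b_x$. The reductions modulo $p$ of the matrices $h$ are parametrized by a normal variety $\Sigma$ over $k$, which is smoothly equivalent to a local model in equal characteristic.

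The tame inertia is the inertia of a Lang cover of $\Sigma$. We compute it on a transversal slice, which is governed by a Richardson variety. For the wild inertia, we let $h$ act on the quotient of $\br I$ by $\br\Gamma_w^+T(k)$. The definition of $\Psi_w$ ensures that this action has no pole along the components of the special fiber of $\Sigma$ which pass through the given point. By normality it has no pole at that point, and Hensel's lemma then produces a \emph{canonical level structure} on the whole tube. This bounds the inertia from above. To bound it from below, we exhibit, for each generator of $\br H_w$, a disc in the tube over which the tower contains a connected Artin--Schreier cover.

\subsection{}
The following earlier results are closest to ours.
\begin{itemize}
\item For one-dimensional formal groups, Drinfeld level structures give the models at all levels, see \cite{KM,HT}. The monodromy of the Lubin--Tate tower is treated by Strauch \cite{St}.
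\item Lau \cite{La} proves that the universal deformation of a bi-infinitesimal $p$-divisible group, without additional structure, has maximal monodromy. He suggests the same for Drinfeld's special formal modules, comp.~\S\ref{ss:drinfeld}.
\item Chen \cite{Ch}, Gleason \cite{Gl} and Gleason--Lim--Xu \cite{GLX} compute the connected components of a whole local Shimura variety at infinite level. Our problem concerns the components above a single tube.
\item The $\Gamma_1(p)$-layer is studied in \cite{HR} and \cite{PR26}. Formula \eqref{eq:div} below is a characteristic $p$ form of the divisor theorem of \cite{PR26}, and the sets $A_w$ occur there in the definition of the face map, see also \cite{Yu}. Our formula for the tame inertia resembles the one of Bonnaf\'e and Rouquier \cite{BR} for Deligne--Lusztig varieties.
\item Takaya \cite{Ta} constructs integral models at depth zero, in general not finite over the parahoric model. Like us, he reads off level structures from the shtuka modulo $p$.
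\end{itemize}
The link between admissible sets and Richardson varieties is due to He and Lam \cite{HL}. Our use of Hensel's lemma is modeled on the theory of the canonical subgroup.

\subsection{}
Several questions remain open. Our results describe $\CS_K$ topologically, and they do not determine its singularities. We do not treat ramified groups, the prime $2$, or the normalization of a parahoric model other than $\CS_I$.

\subsection{}
The paper is organized as follows. In \S2 we study the groups $\Gamma_w$. In \S3 we introduce the tubes and the variety $\Sigma$. The upper bound is proved in \S4, and the lower bound in \S5. In \S6 we return to Shimura varieties, and \S7 contains examples.

\subsection{Notations}
We write $\phi$ for the Frobenius of a perfect ring $R$ and of $W(R)$, and also for the Frobenius endomorphism of a scheme over $\BF_p$. On $k$-points it is $\sigma$. Teichm\"uller lifts are written $[\ ]$.

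\section{The groups $\Gamma_w$}

\subsection{Iwahori groups}
Let $\bar T=T\otimes\BF_p$. A special vertex of the alcove of $\CI$ gives a split reductive model $G_0$ of $G$ over $\br\BZ_p$, with a Borel subgroup $B=TN$ and root homomorphisms $u_\alpha$. These need not be $\sigma$-stable. We take $\mu$ to be dominant. For a perfect $k$-algebra $R$ we have
\[
\bI(R):=\CI(W(R))=\{g\in G_0(W(R))\mid g\bmod p\in B(R)\}=\bI^+(R)\rtimes\bar T(R).
\]
Here $\bI^+$ is pro-unipotent, and $\bar T$ is embedded by Teichm\"uller lifts. We write $\br I^+=\bI^+(k)$ and $I^+=(\br I^+)^\sigma$, and we denote by $\bar g$ the image of $g$ in $\bar T$. The group $\bI$ is the product of its torus part and its root subgroups, in any order.

An affine root $a=\alpha+n$, with gradient $\alpha$, is positive if $U_a=u_\alpha(p^n\br\BZ_p)$ lies in $\br I$. This means that $a>0$ on the base alcove $\mathfrak a$. The element $t_\lambda=\lambda(p)$ acts on $X_*(T)_\BR$ by $x\mapsto x-\lambda$, so that $t_\lambda(a)=a+\la\alpha,\lambda\ra$.

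Let $(\br I_r)_{r>0}$ be the Moy--Prasad filtration of $\br I^+$ at the barycenter $x_0$ of $\mathfrak a$, and put $I_r=\br I_r^\sigma$. The associated graded Lie algebra $\gr\br I^+$ is the positive part of the loop algebra of $G_0\otimes k$. It has a basis vector $X_a$ in degree $a(x_0)$ for each $a>0$, and a copy of $X_*(T)\otimes k$ in each integral degree. For a closed subgroup $\Gamma\subset I^+$, the space $\gr(\Gamma)\otimes k$ is a $\sigma$-stable Lie subalgebra. Conjugation by $I$ preserves each line $kX_a$.

\subsection{The structure of $\Gamma_w$}
Let $f(\alpha)\in\BZ\cup\{\infty\}$ be the least $n$ such that $\alpha+n$ is a sum of positive affine roots with gradients in $\Psi_w$. The function $f$ is concave, and by \cite[\S6.4]{BT},
\[
\br H_w=\exp(L)\cdot\prod_{\alpha\in\Phi}u_\alpha(p^{f(\alpha)}\br\BZ_p),\qquad
L=\sum_{\alpha}p^{f(\alpha)+f(-\alpha)}\br\BZ_p\,\alpha^\vee\subset X_*(T)\otimes p\br\BZ_p .
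\]
The same formula, with $L+\Lambda_w\otimes p\br\BZ_p$ in place of $L$, gives $\br\Gamma_w^+$. This is the group of $k$-points of a connected subgroup $\bGa_w^+\subset\bI^+$, which is defined over $\BF_p$ and normalized by $T$. By Lang's theorem,
\[
\Gamma_w=\Gamma_w^+\rtimes\Theta_w,\qquad\text{where }\ \Gamma_w^+=(\br\Gamma_w^+)^\sigma,\quad\Theta_w=\operatorname{im}\big(T_w(\BF_p)\to T(\BF_p)\big).
\]
Suppose that $\bar T$ splits over $\BF_q$, with $q=p^d$. Then $\Theta_w$ is generated by the images of the maps
\begin{equation}\label{eq:norm}
\BF_q^*\to T(\BF_p),\qquad c\mapsto\prod_{i=0}^{d-1}(\sigma^i\mu')(c^{p^i}),\qquad\mu'\in A_w .
\end{equation}

\begin{lemma}\label{lem:gen}
Assume that $G_\der$ is simply connected. Let $\Gamma\subset H_w$ be a closed subgroup such that $\gr(\Gamma)\otimes k$ contains $X_a$ for every $a>0$ with gradient in $\Psi_w$. Then $\Gamma=H_w$.
\end{lemma}

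\begin{proof}
It suffices to show that $\mathfrak h=\gr(\Gamma)\otimes k$ equals $\gr\br H_w$. The simple factors which meet $\Psi_w$ have a non-zero minuscule coweight. So they are not of type $G_2$, and by (H) the prime $p$ is good for them.

Let $a=a_1+\dots+a_m$ be an affine root with gradient $\alpha$, where each $a_i$ is positive with gradient $\alpha_i\in\Psi_w$. We prove that $X_a\in\mathfrak h$ by induction on $m$. Some $\alpha_i$ has positive scalar product with $\alpha$. If $\alpha=\alpha_i$, the hypothesis applies. Otherwise $a-a_i$ is an affine root, and $[X_{a_i},X_{a-a_i}]$ is $\pm X_a$ or $\pm2X_a$.

Let $Q_n$ be the lattice spanned by the $\alpha^\vee$ with $f(\alpha)+f(-\alpha)\le n$. Taking brackets, we see that $\mathfrak h$ contains the image of $Q_n$ in degree $n$. The group $X_*(T)/Q_n$ has no $p$-torsion, cf.~\cite[I, \S4]{SS}. Hence $Q_n\otimes k$ is the whole degree $n$ part of $\gr\exp(L)$.
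\end{proof}

\begin{lemma}\label{lem:diff}
For $\mu',\mu''\in A_w$, we have $(\mu'-\mu'')(1+p\br\BZ_p)\subset\br H_w$.
\end{lemma}

\begin{proof}
Let $\Delta(\mu',\mu'')$ be the set of roots with value $1$ on $\mu'$ and $-1$ on $\mu''$. For such a root $\alpha$ we have $\pm\alpha\in\Psi_w$, hence $f(\alpha)+f(-\alpha)=1$. So it suffices to show, for any $\mu',\mu''\in W_0\mu$, that $\mu'-\mu''$ is a sum of coroots of elements of $\Delta(\mu',\mu'')$.

If $\mu'\ne\mu''$, they do not lie in a common closed Weyl chamber, so there exists $\alpha\in\Delta(\mu',\mu'')$. Let $\beta\in\Delta(s_\alpha\mu',\mu'')$. The numbers $\la\beta,\mu'\ra=1+\la\beta,\alpha^\vee\ra$ and $\la\beta,s_\alpha\mu''\ra=-1+\la\beta,\alpha^\vee\ra$ both lie in $[-1,1]$. Hence $\beta\in\Delta(\mu',\mu'')\setminus\{\alpha\}$. Since $s_\alpha\mu'=\mu'-\alpha^\vee$, we conclude by induction.
\end{proof}

Let $\mathbf Z_w^+$ be the centralizer of $T_w$ in $\bI^+$, and let $Z_w^+\subset I^+$ be its group of rational points.

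\begin{lemma}\label{lem:norm}
The group $\mathbf Z_w^+$ normalizes $\bGa_w^+$, and $N_w=\Gamma_w^+Z_w^+T(\BF_p)$.
\end{lemma}

\begin{proof}
The group $\mathbf Z_w^+$ centralizes each $\sigma^i\mu'$ with $\mu'\in A_w$, so it normalizes the corresponding unipotent radical. This gives the first assertion and one inclusion. By the Schur--Zassenhaus theorem, $N_w\cap I^+$ is the product of $\Gamma_w^+$ and the centralizer of $\Theta_w$ in $I^+$. It remains to see that a root $\alpha$ which is trivial on $\Theta_w$ vanishes on $\Lambda_w$. By \eqref{eq:norm}, the sum $\sum_{i=0}^{d-1} p^i\la\alpha,\sigma^i\mu'\ra$ is divisible by $q-1$. The coefficients lie in $\{0,\pm1\}$ and $p>2$, so they all vanish.
\end{proof}

\section{Tubes and a model in characteristic $p$}

\subsection{Tubes}
Fix $w\in\Adm(\mu)$ and $b\in\br Iw\br I$. The \emph{tube} $\CT_b$ is the generic fiber of the formal completion, at its base point, of the integral local Shimura variety of \cite[\S25]{SW}. We recall its description from \cite[Thm.~3]{Gl} and \cite[\S3.4]{PR24}.

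Let $S=\operatorname{Spa}(R,R^+)$ be affinoid perfectoid over $k$. Let $\CU_b(S)$ be the set of pairs consisting of an untilt of characteristic zero, given by $(\xi)\subset W(R^+)$, and an element $h\in\CI(W(R^+)[1/\xi])$ with the following two properties: it has type $\mu$ along $\xi$, and it is congruent to $b$ modulo $[\varpi]$ for some pseudo-uniformizer $\varpi$. Let $\hat\bI(S)$ be the group of elements of $\bI(R^+)$ which are congruent to $1$ modulo some $[\varpi]$. Then $\CT_b$ is the quotient of the $v$-sheaf $\CU_b$ by the action $h\mapsto ih\phi(i)^{-1}$ of $\hat\bI$, and $h\phi$ is the Frobenius of the universal shtuka. The tube is a smooth rigid space over $\br\BQ_p$, and it is geometrically connected \cite{Gl,GL}.

Since $\xi$ is a unit in $W(R)$, we can view $h$ as an element of $\bI(R)$. The pro-\'etale $I$-torsor $\BP$ of level structures on $\CT_b$ is the sheaf of solutions of
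\begin{equation}\label{eq:lang}
g=h\phi(g),\qquad g\in\bI(R),
\end{equation}
cf.~\cite[Prop.~22.6.1]{SW}. Put $\pi_0(b)=\varprojlim_K\pi_0(\BP/K)$. This is a transitive $I$-set. We call the stabilizer $\Gamma_b$ of one of its points the \emph{monodromy group}; it is well defined up to conjugation.

\begin{theorem}\label{thm:local}
Under hypothesis {\rm(H)}, the monodromy group $\Gamma_b$ is conjugate to $\Gamma_w$.
\end{theorem}

The proof will be completed in \S\ref{ss:end}.

\subsection{The variety $\Sigma$}
Put $\bar G=G_0\otimes k$, and keep the letters $B$, $N$ for the special fibers. Let $\Sigma\subset\bar G\times\BA^1\times\bar G$ be the closure of
\[
\Sigma^*=\{(g_1,z,g_2)\mid z\ne0,\ g_1\mu(z)g_2\in B\}.
\]
Let $\delta\colon\Sigma^*\to\bar T$ be the torus part of $g_1\mu(z)g_2$.

Let $P$ and $P^-$ be the parabolic subgroups whose roots are $\ge0$, resp.~$\le0$, on $\mu$, and let $M=P\cap P^-$. The closure $\CE$ of the set of triples $(z,\mu(z)e\mu(z)^{-1},e)$ is a smooth subgroup scheme of $\bar G\times\bar G$ over $\BA^1$, with special fiber $\CE_0=P^-\times_MP$, cf.~\cite[\S2]{DG}. The group scheme $B\times B\times\CE$ acts on $\bar G\times\BA^1\times\bar G$, preserving $\Sigma$, by
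\[
(\beta_1,\beta_2,e_1,e_2)\cdot(g_1,z,g_2)=(\beta_1g_1e_1^{-1},\,z,\,e_2g_2\beta_2^{-1}).
\]
The orbits at $z=0$ correspond to the Iwahori double cosets in $G_0(\br\BZ_p)\mu(p)G_0(\br\BZ_p)$, by lifting $g_1$, $g_2$ and forming $g_1\mu(p)g_2$. The same holds with $k[[\pi]]$ in place of $\br\BZ_p$, and the two labelings by elements of $W_0t_\mu W_0$ agree. Let $O_w$ be the orbit with label $w$.

The map $(g_1,z,g_2)\mapsto g_1\mu(\pi+z)g_2$ is a smooth surjection from $\Sigma$ to the Iwahori local model over $k[z]$. The special fiber of the latter is the reduced union of the Schubert cells indexed by $\Adm(\mu)$, see \cite{Zh,HRi}. (Only the adjoint group matters here, so we may assume that $G_\der$ is simply connected.) Therefore $\Sigma$ is normal, and its fiber at $z=0$ is reduced. The irreducible components of this fiber are the closures $Z_{\mu'}$ of the orbits $O_{t_{\mu'}}$, and $Z_{\mu'}$ meets $O_w$ if and only if $\mu'\in A_w$.

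For a perfect $k$-algebra $A$, let $\wt\Sigma(A)$ be the set of triples $(k_1,z,k_2)\in G_0(W(A))\times A\times G_0(W(A))$ whose reduction modulo $p$ lies in $\Sigma(A)$. Thus $\wt\Sigma$ is an inverse limit of perfections of smooth $\Sigma$-schemes. We call such a triple a \emph{presentation} of
\[
h=k_1\mu(\xi)k_2,\qquad\xi=p+[z].
\]
Where $z$ is invertible, we have $h\in\bI$ and $\bar h=\delta$.

\begin{lemma}\label{lem:normal}
Let $\mathfrak n\subset A$ be a radical ideal which contains $z$ and lies in the Jacobson radical. Let $\mu'\in W_0\mu$, and suppose that $h\in G_0(W(A))\mu'(\xi)G_0(W(A))$ has image $\mu'(p)$ over $A/\mathfrak n$. Then $h=k_1\mu'(\xi)k_2$, where $k_1=\prod_{\la\alpha,\mu'\ra=1}u_\alpha(c_\alpha)$ and where $k_1$, $k_2$ have trivial image in $G_0(W(A/\mathfrak n))$.
\end{lemma}

\begin{proof}
Start with any $k_1$, $k_2$. The image of $k_1$ in $\bar G(A/\mathfrak n)$ lies in the parabolic $P'$ whose roots are $\le0$ on $\mu'$. Hence $k_1=\prod u_\alpha(c_\alpha)\cdot k'$, with $k'\in P'(W(A))$ and with each $c_\alpha$ divisible by $p$ over $A/\mathfrak n$. Both $k'$ and the elements $u_\alpha(\xi c)$ stay integral when moved to the right of $\mu'(\xi)$. So we can make $k_1$ trivial over $A/\mathfrak n$, and then $k_2$ is trivial there too.
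\end{proof}

Fix a presentation $\tilde s=(k_1^0,0,k_2^0)\in\wt\Sigma(k)$ of $b$, with image $s\in O_w$.

\begin{lemma}\label{lem:pres}
{\rm a)} Locally for the $v$-topology, each $h\in\CU_b(S)$ has a presentation in $\wt\Sigma(R^+)$ which is congruent to $\tilde s$ modulo $R^{\circ\circ}$.

{\rm b)} A point of $\Sigma(R^+)$ which is congruent to $s$ and has $z\in R^*$ lifts, functorially in $S$, to such a presentation of a point of $\CU_b(S)$.
\end{lemma}

\begin{proof}
a) Locally, we may take $\xi=p+[z]$. The position of $h$ along $\xi$ is a point of a flag variety, which locally is integral by properness, and lifts to some $k_1\in G_0(W(R^+))$. Then $k_2=\mu(\xi)^{-1}k_1^{-1}h$ has no pole along $\xi$, so it lies in $G_0(W(R^+))$. Now apply Lemma \ref{lem:normal} to $(k_1^0)^{-1}h(k_2^0)^{-1}$. The resulting triple lies in $\wt\Sigma(R^+)$ because $h\in\bI(R)$.

b) Use coordinates $c_j$ on the big cell of $G_0$, centered at $k_1^0$, resp.~$k_2^0$, and lift $c_j\in R^{\circ\circ}$ to $[c_j]$.
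\end{proof}

\begin{lemma}\label{lem:val}
Let $V$ be a valuation ring over $k$ with algebraically closed fraction field $C$. If a point of $\wt\Sigma(V)$ with $z\ne0$ specializes to a point above $O_{t_{\mu'}}$, then $h\in\bI(V)\mu'(\xi)\bI(V)$.
\end{lemma}

\begin{proof}
After multiplying by $\bI(V)$ on both sides, we may assume that $h$ specializes to $\mu'(p)$. Write $h$ as in Lemma \ref{lem:normal}, and let $c_{\alpha,0}\in V$ be the reduction of $c_\alpha$ modulo $p$. Since $h\in\bI(C)$ and $k_2$ specializes to $1$, the element $\prod u_\alpha(c_{\alpha,0}/z)$ lies in $B(C)N^-(V)$. Its factors commute, so $c_{\alpha,0}/z\in V$ for $\alpha<0$. For these $\alpha$, subtract $\xi[c_{\alpha,0}/z]$ from $c_\alpha$, and change $k_2$ accordingly. Then $k_1\in\bI(V)$, and hence $k_2\in G_0(W(V))\cap\bI(C)=\bI(V)$.
\end{proof}

In particular, we obtain the divisor formula
\begin{equation}\label{eq:div}
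\operatorname{ord}_{Z_{\mu'}}(\chi\circ\delta)=\la\chi,\mu'\ra,\qquad\chi\in X^*(T).
\end{equation}

\subsection{A transversal slice}
Let $\Sigma'$ be the normalization of $\Sigma$ in the $T(\BF_p)$-cover of $\Sigma^*$ given by the equation $t=\delta\phi(t)$ in $\bar T$.

\begin{proposition}\label{prop:slice}
{\rm a)} The stabilizer in $T(\BF_p)$ of a point of $\Sigma'(k)$ above $O_w$ is $\Theta_w$.

{\rm b)} The finite part of $w$ acts trivially on $X_*(T)/\Lambda_w$.

{\rm c)} If $a>0$ and $w(a)<0$, then the gradient of $a$ lies in $\Psi_w$.
\end{proposition}

\begin{proof}
Write $w=u^{-1}t_\mu v$, with $u,v\in W_0$ and $u$ minimal in $W_Mu$. The element $u^{-1}t_\mu$ sends a root $\alpha>0$ to the positive affine root $u^{-1}\alpha+\la\alpha,\mu\ra$. Hence it is minimal in $u^{-1}t_\mu W_0$. We may take $s=(\dot u^{-1},0,\dot v)$.

\smallskip
\emph{Step 1. The slice.} Put $\CN=\Sigma\cap(\dot u^{-1}N\times\BA^1\times N^-\dot v)$, and let $\CN^*$ be its open part $z\neq0$. We have
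\[
\operatorname{Lie}\CE_0+(\operatorname{Lie}B\oplus\operatorname{Lie}N^-)=\operatorname{Lie}\bar G\oplus\operatorname{Lie}\bar G .
\]
So $\dot u^{-1}N\times N^-\dot v$ is transversal to the orbit of $s$, and the action map $(B\times B\times\CE)\times_{\BA^1}\CN\to\Sigma$ is smooth at $(1,s)$. In particular, $\CN^*$ is non-empty.

On $\CN^*$ we have $g_2\in N^-\dot v\cap N\dot uB$, so $g_2B$ lies in the open Richardson variety $R_{v,u}$. Hence $v\le u$. Write $g_2\in N\dot u\,\eta N$ with $\eta\in\bar T$. Then $\eta$ is a function on $R_{v,u}$, and
\[
\delta=(u^{-1}\mu)(z)\cdot\eta\qquad\text{on }\CN^*.
\]

\emph{Step 2. The interval $[v,u]$.} The roots $\gamma$ with $\gamma^\vee\in\Lambda_w$ form a root subsystem. Let $W'$ be its Weyl group. We claim that $u^{-1}\mu\in A_w$ and that $[v,u]\subset uW'$. This implies b).

By \cite[Prop.~2.5]{KLS}, there is a maximal chain $v=y_0<\dots<y_l=u$ whose elements lie in distinct cosets $W_My_j$. Thus $y_j=s_{\beta}y_{j-1}=y_{j-1}s_{\gamma}$, with $\la\beta,\mu\ra=1$ and $\gamma=y_{j-1}^{-1}\beta>0$. For any $i$, the inverse of $y_{j-1}^{-1}t_\mu y_i$ sends $\gamma$ to the negative affine root $y_i^{-1}\beta-1$. Hence $y_j^{-1}t_\mu y_i<y_{j-1}^{-1}t_\mu y_i$, and so
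\[
w\le u^{-1}t_\mu y_i\le y_i^{-1}t_\mu y_i .
\]
This shows that $y_i^{-1}\mu\in A_w$ for all $i$. Since $\gamma^\vee=y_{j-1}^{-1}\mu-y_j^{-1}\mu$, the chain lies in $uW'$.

To pass to the whole interval, we use an argument of Dyer \cite{Dy}. Any two maximal chains are connected by changing one element at a time \cite[\S2.7]{BB}. So it suffices to show that, for an interval $y_-<y,y'<y_+$ of length two, $y^{-1}y'$ is a power of $y_-^{-1}y_+$. The roots of the four reflections involved lie in the plane of the rotation $y_-^{-1}y_+$. By \cite[Thm.~1.4]{Dy}, we may therefore assume that the group is dihedral, with generators $s_1$, $s_2$. Put $m=\ell(y)$. Then $y^{-1}y'=(s_1s_2)^{\pm m}$, while $y_-^{-1}y_+$ is $(s_1s_2)^{\pm1}$ or $(s_1s_2)^{\pm m}$. The claim follows.

\smallskip
\emph{Step 3. Proof of {\rm a)}.} Choose a reduced word $u=s_{i_1}\cdots s_{i_m}$, and its rightmost reduced subword for $v$. Let $\Omega$ be the set of omitted positions. Form the product whose $j$-th factor is $u_{-\alpha_{i_j}}(c_j)$ for $j\in\Omega$, and $\dot s_{i_j}$ otherwise. By \cite[Prop.~5.2]{MR}, this product lies in $N^-\dot v$, and it defines an open immersion of $\BG_m^\Omega$ into the smooth irreducible variety $R_{v,u}$. For a simple root $\alpha$ we have $u_{-\alpha}(c)\in N\dot s_\alpha\alpha^\vee(c)N$. Hence, up to a constant,
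\[
\eta=\prod_{j\in\Omega}\gamma_j^\vee(c_j),\qquad\gamma_j=s_{i_m}\cdots s_{i_{j+1}}\alpha_{i_j}.
\]
Omitting the letters in $\Omega$ one at a time, from left to right, gives a maximal chain in $[v,u]$, cf.~\cite[\S2.7]{BB}. Its steps are the right multiplications by the $s_{\gamma_j}$. By Step 2, all $\gamma_j^\vee$ lie in $\Lambda_w$.

So on a dense open subset of $\BG_m\times R_{v,u}$, the map $\delta$ lifts to $T_w$, up to a constant. It follows that the cover $\Sigma'/\Theta_w\to\Sigma$ is trivial over $\CN^*$. Its pullback under the action map of Step 1 then comes from an \'etale cover of $B\times B$. Normalization commutes with smooth base change, so $\Sigma'/\Theta_w$ is \'etale over $s$.

Conversely, the stabilizer contains the inertia group along $Z_{\mu'}$ for each $\mu'\in A_w$. By \eqref{eq:div}, this inertia group is the image of \eqref{eq:norm}. These images generate $\Theta_w$.

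\smallskip
\emph{Step 4. Proof of {\rm c)}.} Let $x\in\mathfrak a$ be rational. Then $x'=ux+\mu$ is strictly dominant, and $w^{-1}x=v^{-1}x'$. Choose $m>0$ with $mx\in X_*(T)$, and a point $(\dot u^{-1}n,1,n^-\dot v)\in\CN^*$ with $n\in N\cap uN^-u^{-1}$. Writing $\pi^\lambda=\lambda(\pi)$, consider
\[
\big(\dot u^{-1}\pi^{-mux}n\pi^{mux},\ \pi^m,\ \pi^{-mx'}n^-\pi^{mx'}\dot v\big).
\]
This is an arc in $\Sigma$ centered at $s$, along which $\delta$ has valuation $m(w^{-1}x-x)$.

Now let $a>0$ have gradient $\alpha\notin\Psi_w$. By \eqref{eq:div} and normality, $\alpha\circ\delta$ is regular at $s$. Hence $\la\alpha,w^{-1}x-x\ra\ge0$, and so $w(a)(x)=a(w^{-1}x)\ge a(x)>0$.
\end{proof}

\section{Canonical level structures}

\subsection{The tame part}\label{ss:tame}
Three smooth group schemes act on the cover $t=\delta\phi(t)$ of $\Sigma^*$, and hence on $\Sigma'$. The first is $\CE$. The second is $\BG_m$, acting by $(g_1,z,g_2)\mapsto(g_1,cz,\mu(c)^{-1}g_2)$. Both of these fix $t$. The third is
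\[
\wt B=\{(\beta_1,\beta_2,t')\in B\times B\times\bar T\mid t'\phi(t')^{-1}=\bar\beta_1\bar\beta_2^{-1}\},
\]
which multiplies $t$ by $t'$. Put $\CL(b)=\pi_0(\BP/I^+)$.

\begin{proposition}\label{prop:tame}
There is a $T(\BF_p)$-equivariant bijection from $\CL(b)$ to the set $\Sigma'_s$ of points of $\Sigma'$ above $s$. In particular, the image of $\Gamma_b$ in $T(\BF_p)$ is $\Theta_w$.
\end{proposition}

\begin{proof}
A point of $\BP/I^+$ above $h\in\CU_b(S)$ is a solution $t\in\bar T(R)$ of $t=\bar h\phi(t)$. Together with a presentation of $h$ as in Lemma \ref{lem:pres}, it defines an $R$-point of $\Sigma'$. This is an $R^+$-point, because $\Sigma'$ is finite over $\Sigma$. Its reduction modulo $R^{\circ\circ}$ is a locally constant function $S\to\Sigma'_s$.

Changing the presentation, or acting by $\hat\bI$, moves the $R^+$-point by $R^+$-points of $\CE$, $\BG_m$ and $\wt B$ which are congruent to $1$. This does not change the reduction. So we obtain an equivariant map $\CL(b)\to\Sigma'_s$ between transitive $T(\BF_p)$-sets.

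Let $s'\in\Sigma'_s$. The completion of $\Sigma'$ at $s'$ is normal, so its rigid generic fiber over $k(\!(z)\!)$ is connected \cite[Lem.~7.3.5]{dJ}. By Lemma \ref{lem:pres} b), the perfection of this generic fiber maps to $\BP/I^+$, equivariantly for the stabilizer of $s'$. Hence this stabilizer fixes an element of $\CL(b)$, and our map is bijective. The last assertion follows from Proposition \ref{prop:slice} a).
\end{proof}

\subsection{The wild part}\label{ss:wild}
Put $\br D=\br\Gamma_w^+\bar T(k)$ and $D=\br D^\sigma=\Gamma_w^+T(\BF_p)$. For $r>0$, take the Greenberg transform of $\CI\otimes\BZ/p^n$ for some $n\ge r$. This is a smooth connected solvable group over $\BF_p$. Let $Y_r$ be its quotient by the reduced subgroup given by $\br D\br I_r$, with base point $e$. It is smooth, and it is affine, being a homogeneous space of a solvable group. We have $\varprojlim Y_r(k)=\br I/\br D$.

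By Lang's theorem and \eqref{eq:lang}, the pullback of $\BP/DI_r$ to $\CU_b$ is the sheaf of solutions of
\begin{equation}\label{eq:fix}
y=h\phi(y),\qquad y\in Y_r(R).
\end{equation}
Let $\wt\Sigma_w\subset\wt\Sigma$ be the open complement of the inverse images of the $Z_{\mu'}$ with $\mu'\notin A_w$. It contains $\tilde s$.

\begin{proposition}\label{prop:extend}
The map $(h,y)\mapsto hy$, defined for $z\ne0$, extends to a morphism $\psi\colon\wt\Sigma_w\times Y_r\to Y_r$.
\end{proposition}

\begin{proof}
For a regular function $F$ on $Y_r$, write $F(hy)=\sum_jc_j(h)F_j(y)$, with the $F_j$ linearly independent over $k$. We must show that the $c_j$ are regular on $\wt\Sigma_w$. They are linear combinations of the functions $h\mapsto F(hy)$ with $y\in Y_r(k)$. Up to a $p$-power, such a function is defined on the locus $z\ne0$ of a smooth $\Sigma$-scheme, which is normal. So it suffices to exclude a pole above $Z_{\mu'}$, for $\mu'\in A_w$. By Lemma \ref{lem:val}, this follows once we show that
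\[
\mu'(\xi)\,Y_r(V)\subset Y_r(V)
\]
for every valuation ring $V$ as in that lemma.

A point of $Y_r(V)$ lifts to $\bI(V)$. Order the factors of the lift so that the roots in $\Psi_w$ come last. These factors fix $e$, so the point has the form $ge$, with
\[
g=t\prod_{\alpha\notin\Psi_w}u_\alpha(c_\alpha)\in\bI(V),\qquad t\in T(W(V)).
\]
The element $\mu'(\xi)=\mu'([z])\,\mu'(1+p[z]^{-1})$ fixes $e$, so $\mu'(\xi)ge=\mu'(\xi)g\mu'(\xi)^{-1}e$. This conjugation multiplies $c_\alpha$ by $\xi^{\la\alpha,\mu'\ra}$. The exponent is non-negative for $\alpha\notin\Psi_w$, so the conjugate lies in $\bI(V)$.
\end{proof}

By Lemma \ref{lem:pres}, the automorphism of $Y_r\otimes R$ given by any $h\in\CU_b(S)$ extends to an endomorphism $\psi_h$ of $Y_r\otimes R^+$. Its reduction modulo $R^{\circ\circ}$ is $\psi(\tilde s,\cdot\,)$. In particular, the latter does not depend on the presentation $\tilde s$ of $b$, and we denote it by $\psi_b$. These maps are compatible as $r$ varies, and $\psi_{ibi'}=i\circ\psi_b\circ i'$ for $i,i'\in\br I$. Put
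\[
\CC(b)=\{y\in\br I/\br D\mid y=\psi_b(\sigma y)\}.
\]

\begin{theorem}\label{thm:canonical}
The set $\CC(b)$ is non-empty. For each $y\in\CC(b)$, there is a unique section of $\BP/D$ over $\CT_b$ which is given, for all $r$, by a solution of \eqref{eq:fix} in $Y_r(R^+)$ with reduction $y$.
\end{theorem}

\begin{proof}
We construct an element of $\CC(b)$ along the jumps of the filtration. For small $r$, the variety $Y_r$ is a point. The fibers of $Y_{r+}(k)\to Y_r(k)$ are torsors under the $k$-vector space $\gr_r\br I^+/\gr_r\br\Gamma_w^+$, acting on the left. For $z\ne0$, the element $h$ induces affine maps between these fibers, with linear part $\operatorname{Ad}(\delta)$. The weights which occur are $0$ or roots outside $\Psi_w$. By \eqref{eq:div}, the linear part is therefore regular on $\wt\Sigma_w$, and $\psi_b$ is also affine on the fibers. To lift a solution from $Y_r$ to $Y_{r+}$, we thus have to solve an equation $v=\ell(\sigma v)+c$, with $\ell$ linear. This is always possible over $k$.

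Now let $h\in\CU_b(S)$. The equation $y=\psi_h(\phi(y))$ defines an \'etale scheme over $R^+$, because $Y_r$ is smooth and $\phi$ has zero differential. The pair $(R^+,R^{\circ\circ})$ is henselian, so an element $y\in\CC(b)$ lifts uniquely to a solution $y_h\in Y_r(R^+)$. By uniqueness, $y_h$ is functorial in $S$, is compatible as $r$ varies, and satisfies $y_{ih\phi(i)^{-1}}=iy_h$ for $i\in\hat\bI(S)$. Hence it descends to $\CT_b$.
\end{proof}

\begin{corollary}\label{cor:upper}
A conjugate of $\Gamma_b$ is contained in $\Gamma_w$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:canonical}, a conjugate of $\Gamma_b$ lies in $D$. By Proposition \ref{prop:tame}, its image in $T(\BF_p)$ is $\Theta_w$.
\end{proof}

\section{The lower bound}

\subsection{Artin--Schreier covers of discs}

\begin{proposition}\label{prop:disc}
Let $\Gamma=\Gamma_b\cap I^+\cap G_\der(\BQ_p)$. Then $\gr(\Gamma)\otimes k$ contains $X_a$ for every positive affine root $a=\alpha+n$ with $\alpha\in\Psi_w$.
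\end{proposition}

\begin{proof}
The assertion is invariant under conjugation of $\Gamma_b$, and under $a\mapsto\sigma(a)$. So we may assume that $\la\sigma\alpha,\mu'\ra=-1$ for some $\mu'\in A_w$. Put $\beta=\sum_{i\ge1}p^{-i}\sigma^i\alpha\in X^*(T)_\BQ$. Then
\[
\la\beta,\mu'\ra\le-\frac1p+\frac1{p(p-1)}<0 .
\]
Let $\chi\in X^*(T)$ be a positive multiple of $\beta$. By \eqref{eq:div}, the function $\chi\circ\delta$ has a pole along a divisor through $s$. So the closure of its graph contains $(s,\infty)$, and it has a pole along some arc centered at $s$ whose generic point lies in $\Sigma^*$. By Lemma \ref{lem:pres} b), this arc gives a point $h_0$ of $\CU_b$ over a complete algebraically closed field $C$. The valuation $\nu\in X_*(T)_\BR$ of $\bar h_0$ satisfies $\la\beta,\nu\ra<0$.

Choose $g_0\in\bI(C)$ with $g_0=h_0\phi(g_0)$. The valuation $\theta$ of $\bar g_0$ satisfies $\theta=\nu+p\sigma\theta$, and hence $\theta=-\sum_{i\ge1}p^{-i}\sigma^{-i}\nu$. So $c=\alpha(\bar g_0)^{-1}$ has valuation $\la\beta,\nu\ra$, that is, $|c|>1$.

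Take a closed perfectoid disc over $C$, with coordinate $t$ and with radius $\rho<1$ such that $|c|\rho>1$. Map it to $\CU_b$ by
\[
h=u_\alpha(p^n[t])\,h_0 .
\]
With $g=g_0g'$, the equation \eqref{eq:lang} becomes
\[
g'=\big(g_0^{-1}u_\alpha(p^n[t])g_0\big)\,\phi(g').
\]
Put $r=a(x_0)$. The factor in parentheses lies in the $r$-th step of the filtration of the derived group, and has leading term $ctX_a$. Hence the monodromy group $\Gamma'$ over the disc lies in $I_r\cap G_\der(\BQ_p)$, and therefore in a conjugate of $\Gamma$. Its image in $\gr_rI^+$ is the monodromy group of the equation $y-\phi(y)=ctX_a$.

Let $\ell$ be an $\BF_p$-linear form on $\gr_rI^+$ which kills this image, and extend it $k$-linearly. Then the cover $y-y^p=\ell(X_a)ct$ of the disc is split. If $\ell(X_a)\ne0$, this cover is itself a disc, with coordinate $y$, because $|c|\rho>1$. So $\ell(X_a)=0$. It follows that $X_a\in\gr(\Gamma')\otimes k$.
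\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}\label{ss:end}
Let $T_0=\operatorname{Res}_{\BZ_q/\BZ_p}\BG_m$, with its standard cocharacter $\mu_0$. The $\sigma$-conjugates of $\mu_0$ form a basis of $X_*(T_0)$.

\smallskip
\emph{Step 1. A special case.} Suppose that $G_\der$ is simply connected, that $(G/G_\der,\mu)=(T_0,\mu_0)$, and that $T$ splits over $\BZ_q$. Then the kernel of $\Lambda_w\to X_*(T_0)$ is spanned by the $\sigma$-conjugates of the differences $\mu'-\mu''$ of elements of $A_w$. By Lemma \ref{lem:diff}, we get $\Gamma_w^+\cap G_\der(\BQ_p)=H_w$.

By Corollary \ref{cor:upper}, we may assume that $\Gamma_b\subset\Gamma_w$. Proposition \ref{prop:disc} and Lemma \ref{lem:gen} then show that $\Gamma_b\supset H_w$. The push-out of $\BP$ to $T_0(\BZ_p)$ comes from the Lubin--Tate extension of $\br\BQ_p$ with group $\BZ_q^*$. Since $\CT_b$ is geometrically connected, $\Gamma_b$ surjects onto $T_0(\BZ_p)$. Passing to pro-$p$ Sylow subgroups, we obtain $\Gamma_b\supset\Gamma_w^+$. Proposition \ref{prop:tame} now gives $\Gamma_b=\Gamma_w$.

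\smallskip
\emph{Step 2. The general case.} Choose a $z$-extension $G_1\to G$ which splits over $\br\BQ_p$, and a lift $\mu_1$ of $\mu$. For suitable $q$, there is a homomorphism $T_0\to G_{1,\rm ab}$ which sends $\mu_0$ to the image of $\mu_1$, and the group $G'=G_1\times_{G_{1,\rm ab}}T_0$ with the cocharacter $(\mu_1,\mu_0)$ is as in Step 1.

The map $G'\to G$ identifies the root systems and the admissible sets. It is bijective on the groups $H_w$ and surjective on the lattices $\Lambda_w$. Hence it is surjective on the groups $\Gamma_w$. By Lang's theorem for $w\sigma$, we may assume, after $\sigma$-conjugation by $T(\br\BZ_p)$, that $b$ lifts to an element $b'$ in the double coset of $w$ for $G'$. The map $\CT_{b'}\to\CT_b$ and Step 1 show that $\Gamma_b$ contains a conjugate of $\Gamma_w$. A closed subgroup of a profinite group cannot properly contain one of its conjugates. So Corollary \ref{cor:upper} completes the proof. \qed

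\section{Shimura varieties}

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:strata}}
We use two of the defining properties of the canonical model \cite[\S4.2]{PR24}. First, the shtuka attached to the $I$-torsor of level structures on the generic fiber extends over $\CS_I$. Second, for $x\in\CS_I(k)$, the completion of $\CS_I\otimes\br\BZ_p$ at $x$ is isomorphic to the completion of the integral local Shimura variety of $b_x$ at its base point, compatibly with the shtukas. Note that $E$ is unramified over $\BQ_p$, by (H).

It follows that the cover $\BP/K$ of $\CT_{b_x}$ is the disjoint union of the generic fibers of the completions of $\CS_K\otimes\br\BZ_p$ at the points above $x$. These completions are normal, so their generic fibers are connected \cite[Lem.~7.3.5]{dJ}. Therefore
\begin{equation}\label{eq:fiber}
\{x'\in\CS_K(k)\text{ above }x\}=\pi_0(b_x)/K ,
\end{equation}
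and Theorem \ref{thm:main} follows from Theorem \ref{thm:local}.

The degree of $\CS_K\to\CS_I$ at the point $\Gamma_wgK$ is the index of $\Gamma_w\cap gKg^{-1}$ in $\Gamma_w$. As $\CS_I$ is normal, this gives ii) of the corollary.

For i), we may assume that $K$ is normal in $I$; the general case follows by taking quotients. Let $\Delta$ be the image of $\Gamma_w$ in $I/K$, with normalizer $N(\Delta)$. All stabilizers of points above $\CS_{I,w}$ are conjugate to $\Delta$. So the reduced inverse image of $\CS_{I,w}$ is the disjoint union of the fixed loci of the conjugates of $\Delta$, which are closed. The group $N(\Delta)/\Delta$ acts freely on the fixed locus of $\Delta$. The quotient is finite and bijective over $\CS_{I,w}$, and hence has the same perfection. \qed

\subsection{Proof of Theorem \ref{thm:LR}}\label{ss:points}
For $b\in\br Iw\br I$, let $F(b)$ be the set of sections of $\BP/\Gamma_w$ over $\CT_b$. By Theorem \ref{thm:local}, it is a torsor under $N_w/\Gamma_w$, and
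\begin{equation}\label{eq:induce}
\pi_0(b)=F(b)\times^{N_w}I .
\end{equation}
Our task is to compute $F(b)$.

\subsubsection{The choice of $\dot w$}
Let $\bar T_w\subset\bar T$ be the image of $T_w$. By \eqref{eq:div} and normality, the image of the coordinate $t$ in $\bar T/\bar T_w$ extends to a morphism on $\Sigma'$ near $\Sigma'_s$. This defines a map $\CL(b)\to(\bar T/\bar T_w)(k)$.

Consider pairs $(\dot w,c_w)$, where $\dot w$ is a lift of $w$ to the normalizer of $T$ in $G(\br\BQ_p)$ and $c_w\in\CL(\dot w)$. We call such a pair \emph{normalized} if $\psi_{\dot w}(e)=e$ and $c_w$ has trivial image in $\bar T/\bar T_w$. For any lift $\dot w$, the point $\psi_{\dot w}(e)$ is fixed by $\bar T$, so it lies in $T(\br\BZ_p)e$. We can therefore achieve the first condition by changing the lift, and then the second by the action of $\wt B$.

The normalized pairs form a torsor under the connected group $(T(\br\BZ_p)\cap\br\Gamma_w^+)\times\bar T_w/\Theta_w$. By Lang's theorem, we can choose them for all $w$ compatibly with the action of $\sigma^{[E:\BQ_p]}$. We fix such a choice.

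\subsubsection{Two isogenies}
Consider the isogenies $\bar T/\Theta_w\to\bar T$ and $\bar T/\Theta'_w\to\bar T$, given by $t\mapsto t\phi(t)^{-1}$ and by $t\mapsto t\,w\phi(t)^{-1}$. They correspond to the sublattices
\[
(1-p\sigma)X_*(T)+\Lambda_w\qquad\text{and}\qquad(1-pw\sigma)X_*(T)+\Lambda_w .
\]
These are equal by Proposition \ref{prop:slice} b). So the two isogenies are canonically isomorphic, compatibly with the projections to $\bar T/\bar T_w$. Comparing kernels, we obtain
\begin{equation}\label{eq:ker}
T(\BF_p)/\Theta_w=\bar T(k)^{w\sigma}/\Theta'_w .
\end{equation}

\begin{proposition}\label{prop:F}
For $b\in\br Iw\br I$, there is a bijection
\[
F(b)\simeq\{g\in\br I\mid g^{-1}b\sigma(g)\in\br\Gamma_w^+\dot w\br\Gamma_w^+\}\big/\,\br\Gamma_w^+\Theta'_w ,
\]
compatible with $\sigma$-conjugation of $b$ by $\br I$. The subgroup $Z_w^+\subset N_w$ acts by right translations, and so does $T(\BF_p)$, through \eqref{eq:ker}.
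\end{proposition}

\begin{proof}
We have $I/\Gamma_w=I/D\times T(\BF_p)/\Theta_w$. So Theorem \ref{thm:canonical} and Proposition \ref{prop:tame} give an injection $\CC(b)\times\CL(b)\to F(b)$. We compute the two factors, and then prove surjectivity.

\smallskip
\emph{The wild factor.} By Proposition \ref{prop:slice} c), we have $\br Iw\br I=\br I\dot w\br D$. For $b'=i\dot wd$ in this set, $\psi_{b'}(e)=ie$. Hence $\psi_{b'}(e)=e$ if and only if $b'\in\br D\dot w\br D$. Taking $b'=g^{-1}b\sigma(g)$, we get
\[
\CC(b)=\{g\in\br I\mid g^{-1}b\sigma(g)\in\br D\dot w\br D\}/\br D .
\]

\emph{The tame factor.} Define $\epsilon(b)\in\bar T(k)$ by $b\in\br I^+\epsilon(b)\dot w\br I^+$. We pass to perfections, and view $\epsilon$ as a morphism $O_w\to\bar T$. The inverse image $O'_w\subset\Sigma'$ of $O_w$ is a torsor under $T(\BF_p)/\Theta_w$, a group of order prime to $p$. The fiber $\epsilon^{-1}(1)$ is an orbit of $N\times N\times\CE_0$ with unipotent stabilizers. Hence the orbit of $c_w$ is a section of $O'_w$ over this fiber. Translating this section by the elements $(t\phi(t)^{-1},1,t)$ of $\wt B$, we obtain an $\CE_0$-invariant lift of $\epsilon$,
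\[
\kappa\colon O'_w\to\bar T/\Theta_w=\bar T/\Theta'_w .
\]
It gives a bijection, independent of the presentation of $b$,
\[
\CL(b)=\{t\in\bar T(k)\mid t\,w\sigma(t)^{-1}=\epsilon(b)\}/\Theta'_w .
\]
This respects the projections to $\bar T/\bar T_w$, by the normalization of $c_w$. The $\sigma$-conjugation by $i\in\br I$ multiplies $\kappa$ by $\bar i$, up to an element of the finite group \eqref{eq:ker}. That element is trivial, because $\bI$ is connected.

Since $\br I/\br\Gamma_w^+=\br I/\br D\times\bar T(k)$, the two formulas identify $\CC(b)\times\CL(b)$ with the set in the statement. The action of $T(\BF_p)$ is as asserted.

\smallskip
\emph{Surjectivity.} By Lemma \ref{lem:norm}, it suffices to show that $\zeta\in Z_w^+$ takes the section attached to $g$ to the section attached to $g\zeta$. As $\CT_b$ is connected, we can check this at one point $h$ of $\CU_b$ over a complete algebraically closed field $C$.

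Write $g=g_+\bar g$. At $h$, the section attached to $g$ is represented by a solution $\gamma_0\gamma_1t$ of \eqref{eq:lang}. Here $\gamma_0\in\bI^+(O_C)$ reduces to $g_+$, and $\gamma_1\in\bGa_w^+(C)$, and $t\in\bar T(C)$. The image of $t$ in $\bar T/\bar T_w$ is integral and reduces to the image of $\bar g$. So $t\zeta t^{-1}$ lies in $\mathbf Z_w^+(O_C)$ and reduces to $\bar g\zeta\bar g^{-1}$. By Lemma \ref{lem:norm},
\[
\gamma_0\gamma_1t\zeta e=\gamma_0(t\zeta t^{-1})e .
\]
This is an integral solution of \eqref{eq:fix} with reduction $g\zeta e$. Hence $g\zeta e\in\CC(b)$, and the solution is its unique lift. Finally, $\zeta$ does not change the tame factor.
\end{proof}

Now let $b$ be as in \eqref{eq:unif}. Apply Proposition \ref{prop:F} to $g^{-1}b\sigma(g)$, for $g\br I\in X_w(b)$. It shows that $X_w^\infty(b)\to X_w(b)$ is an $N_w/\Gamma_w$-torsor, with fibers $F(g^{-1}b\sigma(g))$. By \eqref{eq:fiber} and \eqref{eq:induce}, the pullback of $\CS_K(k)$ to $X_w(b)$ is $X_w^\infty(b)\times^{N_w}I/K$. This identification depends only on $g^{-1}b\sigma(g)$, so it is $J(\BQ)$-equivariant.

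Put $m=[E:\BQ_p]$. The map $g\mapsto(b\sigma)^m(g)$ replaces $g^{-1}b\sigma(g)$ by its image under $\sigma^m$. All our constructions commute with $\sigma^m$, by the choice of the pairs $(\dot w,c_w)$. This gives the action of the Frobenius, and proves Theorem \ref{thm:LR}. \qed

\section{Some examples}\label{s:ex}

\subsection{The Lubin--Tate and Drinfeld cases}\label{ss:drinfeld}
Let $G=\GL_n$, with $W_0\mu=\{-e_1,\dots,-e_n\}$. Then $A_w=\{-e_i\mid i\in Q\}$ for a non-empty set $Q$ of indices. The group $\Gamma_w$ consists of the matrices in $I$ whose rows outside $Q$ are those of the unit matrix. This is what Drinfeld level structures give.

Now let $G$ be the multiplicative group of a central division algebra over $\BQ_p$, with the same $\mu$. Then $\sigma$ permutes the $e_i$ transitively. So $\Psi_w=\Phi$ and $\Lambda_w=X_*(T)$, and $\Gamma_w=I$ for every $w$. Thus the Tate module of the universal deformation of any special formal module has maximal monodromy. This confirms, over $\BQ_p$, the characteristic zero part of the suggestion in \cite{La}.

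\subsection{Picard modular surfaces}
Let $G$ be the unramified group $\mathrm{GU}_3$. Then $X_*(T)=\BZ^3\oplus\BZ$, with $\sigma(x_1,x_2,x_3;y)=(y-x_3,y-x_2,y-x_1;y)$. Take $w=t_{\mu'}$ with $\mu'=-(0,1,0;1)$. The corresponding stratum has dimension two and is supersingular. We find
\[
\Psi_w=\{\pm(e_1-e_2),\pm(e_2-e_3)\},\qquad f(e_3-e_1)=2 .
\]
So $\Gamma_w^+$ has index $p$ in $I^+$. The group $\Gamma_w$ is normal in $I$, of index $p(p^2-1)$. For every open $K\subset\Gamma_w$, however small, each point of this stratum has exactly $p(p^2-1)$ points of $\CS_K$ above it.

\subsection{Spinor similitudes}
Let $G$ be the split group $\mathrm{GSpin}_{2n}$, with $n\ge4$ and with $W_0\mu=\{\pm e_i\}$ modulo the center. Let $\tau\in\Adm(\mu)$ be the element of length zero, and take $w=\tau s_1s_2$. Then $A_w=W_0\mu\setminus\{e_1,e_2\}$. So $\Psi_w$ consists of all roots except $-e_1-e_2$, which is the gradient of a simple affine root, and $\Lambda_w=\Lambda_\tau$. Hence $\Gamma_w$ has index $p$ in $\Gamma_\tau$.

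The set $A_w$ contains $\pm e_3$, so $w$ and $\tau$ have the same image under the face map of \cite{PR26}. The wild inertia is therefore not determined by the face map.

\end{document}
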